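\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Vm}{V_{\min}}

\begin{document}

\title[Fillings of least renormalized volume]{Fillings of least renormalized volume
for Riemann surfaces of low genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every closed Riemann surface of genus two to six, the hyperbolic fillings
of least renormalized volume are handlebodies and their renormalized volume is negative.
This settles Maldacena's conjecture and the handlebody dominance conjecture in these genera.
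In every genus at least two, we show that fillings of least renormalized volume exist, are finite
in number, and have no closed geodesic of length at most $5$.
\end{abstract}

\maketitle

\section{Introduction}\label{sect intro}

A conformal manifold is usually the conformal infinity of many asymptotically hyperbolic (AH)
Einstein manifolds. In the AdS/CFT correspondence the leading contribution comes from the one
of least renormalized volume. When the conformal infinity is a Riemann surface, this
manifold has been conjectured to be a handlebody of negative renormalized volume.
We prove this for all surfaces of genus two to six.

Our starting point is the work of Lu, Qing and Zheng \cite{LQZ}. They constructed Fischer's
conformal Ricci flow \cite{Fi04} (CRF) on AH manifolds, and proposed it as a way to look for
canonical metrics with a given conformal infinity. For $3$-dimensional metrics with scalar
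curvature $R=-6$ and traceless Ricci tensor $E=\Rc+2g$, the flow reads
\begin{equation}\label{eq crf}
\partial_t g=-2E-2pg, \qquad (-\Delta+3)p=\tfrac12|E|^2 .
\end{equation}
The first term does not change the volume form, and the pressure $p$ restores the scalar
curvature by a conformal change. Integrating the pressure equation suggests that the
renormalized volume changes at the rate
\begin{equation}\label{eq crf volume}
-3\int p\,dv=-\frac12\int|E|^2\,dv .
\end{equation}
We apply this mechanism to metrics obtained by cutting and regluing hyperbolic ones, for which
$E$ is concentrated on a surface. The existence theorem of \cite{LQZ} concerns regular data in
dimension at least four and is not used. We take a single step of the flow, followed by the
conformal correction, and rely on Perelman's work for the long time comparison.
\\

We now fix the terminology. Throughout, $X$ is a closed Riemann surface, possibly disconnected,
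whose components have genus at least two. Lengths on $X$ refer to its hyperbolic metric, and
$X^*$ is the conjugate surface. A \emph{filling} of $X$ is an oriented convex cocompact
hyperbolic $3$-manifold $M$ together with a biholomorphism from its conformal boundary to $X$.
It may be disconnected but has no closed component. A filling is \emph{Schottky} if $M\cup X$ is
a handlebody. The renormalized volume $V(M)$, recalled in \S\ref{subsec ends}, is normalized to vanish
on the Fuchsian filling of $X\sqcup X^*$. Let $\Vm(X)$ be the infimum of $V$ over the fillings
of $X$ of all topological types. A filling which attains it is a \emph{minimizer}.

Our main result is the following.

\begin{theorem}\label{thm main}
Suppose that every component of $X$ has genus at most $6$. More generally, suppose that the simple
closed geodesics of length at most $7/5$ cut $X$ into pieces of genus at most $6$. Then $X$ has a
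minimizer, and every minimizer is a disjoint union of Schottky fillings of the components of $X$,
each of which has negative renormalized volume.
\end{theorem}

Maldacena's conjecture (\cite{VP19}, \cite[\S1]{CGS}) states that every connected $X$ has a Schottky
filling with $V<0$. The conjecture that handlebodies dominate all other fillings goes back to Yin
\cite{Yi08a,Yi08b} (see also \cite{MRW,MaRW}). Theorem \ref{thm main} proves both in genus two to six.
It also shows that, in these genera, a wormhole joining several boundary components
(cf. \cite{MM04}) is never a minimizer.

To our knowledge neither conjecture was known on the whole moduli space in any genus $\mathsf g\geq2$.
Vargas Pallete \cite{VP19} found a Schottky filling with $V<0$ when $\mathsf g-1$ curves cut $X$ into holed
tori and their lengths satisfy $(\sum\sqrt{\ell_i})^2<\pi(\pi-2)(\mathsf g-1)/3$. Cremaschi, Giovannini and
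Schlenker \cite{CGS} did so when $X$ has enough short curves, for instance a pants decomposition with
lengths below $0.874$, or one curve of length below a constant of order $\mathsf g^{-3}$. In genus two,
Maxfield, Ross and Way \cite{MRW} checked numerically, on a two-parameter family, that handlebodies
dominate the quotients of the Fuchsian filling. We do not decide the conjectures for general surfaces
of genus at least $7$. The case of genus $6$, and only that case, uses a computer-assisted
systole bound from \cite{FBP}.
\\

The second result holds in every genus. A closed geodesic in a filling has a complex length
$\ell+i\theta$, with rotation angle $|\theta|\leq\pi$.

\begin{theorem}\label{thm length}
$($i$)$ Every $X$ has at least one minimizer, and only finitely many.

\noindent$($ii$)$ Every closed geodesic in a minimizer has length $\ell>5$. If it is primitive and
$\theta=0$, then $\ell>5.8$.
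\end{theorem}

Part (i) answers a question in \cite[\S1]{CGS}. Part (ii) is an analog of the familiar fact
that the dominant solid torus filling a flat torus has a core of length at least
$\sqrt3\pi\approx5.44$.

Several ingredients come from earlier work. Doubling along minimal surfaces, and replacing a tube
by a cusp, were combined with Perelman's theorem by Agol, Storm, Thurston and Dunfield \cite{AST}.
We use the first construction and a variant of the second. Reflection arguments for
gravitational actions appear in \cite{CMW}. Lower bounds for the renormalized volume under
$R\geq-6$ are proved in \cite{DKM} and, in great generality, in \cite{SV26}. We include a proof of the
version that we need, Theorem \ref{thm comparison}, and do not claim it as new.
\\

The article is organized as follows. In \S\ref{sect prelim} we collect facts about ends, closed
approximations and conformal corrections. In \S\ref{sect length} we prove the volume comparison and
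Theorem \ref{thm length}. In \S\ref{sect main} we prove Theorem \ref{thm main}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries for AH $3$-manifolds}\label{sect prelim}

The material in this section is mostly standard. General references are \cite{KS08,Ma16,Th}.

\subsection{Notations and ends of fillings}\label{subsec ends}
Let $\hat g$ be the hyperbolic metric of $X$ and $|X|$ its area. For a smooth trace-free self-adjoint
endomorphism $b$ of $TX$ and for $r$ large, put
\begin{equation}\label{eq end}
g_b=dr^2+\hat g(B_r\,\cdot,B_r\,\cdot),\qquad B_r=(\cosh r) I+e^{-r}b .
\end{equation}
Near infinity every filling $M$ has the form \eqref{eq end}. Here $2e^{-r}$ is the geodesic defining
function of $\hat g$, and $b$ is a fixed multiple of the real part of the Schwarzian derivative of the
developing map of the conformal boundary \cite{KS08}. We write $M_r$ for the complement of
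$X\times(r,\infty)$, and use the same notation for all manifolds with such ends. The renormalized
volume is
\begin{equation}\label{eq def V}
V(M)=\lim_{r\to\infty}\big(\vol M_r-v(r)\big),\qquad v(r)=|X|\int_0^r\cosh^2t\,dt .
\end{equation}
The limit exists since $\det B_r=\cosh^2r+e^{-2r}\det b$, and it agrees with the definition in \cite{CGS}.
The Fuchsian filling of $X\sqcup X^*$ is $X\times\mathbb R$ with $b=0$, and has $V=0$.

\begin{lemma}\label{lem uniform end}
The tensors $b$ of all fillings of $X$ lie in a bounded subset of a finite-dimensional space. There is
$r_0=r_0(X)$ such that, in every filling, \eqref{eq end} holds on an embedded copy of
$X\times[r_0,\infty)$ whose level surfaces are strictly convex. In particular
$|V(M)-\vol M_{r_0}|\leq C(X)$.
\end{lemma}

\begin{proof}
The developing map is injective on each disc whose radius is the injectivity radius of $X$. So the
Kraus--Nehari inequality bounds its Schwarzian derivative, a holomorphic quadratic
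differential, in terms of $X$. Choose $r_0$ so that $B_r>0$ and $\partial_rB_r>0$ for $r\geq r_0$ and all such $b$.
Following the normal geodesics backwards extends the end to a proper local isometry
$X\times[r_0,\infty)\to M$.

Let $r_1\geq r_0$ be the least number such that this map is injective on $\{r>r_1\}$. Suppose two points of
$\{r\geq r_1\}$ have the same image $q$. By strict convexity, the part of $\{r>r_1\}$ near either point covers
more than half of a small ball about $q$, which contradicts injectivity. So the map is injective
on $\{r\geq r_1\}$. If $r_1>r_0$ it is then injective on a slightly larger set, hence $r_1=r_0$.
\end{proof}

A \emph{test metric} for $X$ is a smooth metric $g$ on the interior $N$ of a compact oriented
$3$-manifold with boundary $X$, which equals some $g_b$ near infinity. With $R^-=\max\{-R,0\}$ we set
\begin{equation}\label{eq def A}
\A(g)=\lim_{r\to\infty}\Big(\int_{N_r}(R^-/6)^{3/2}\,dv_g-v(r)\Big).
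\end{equation}
Thus $\A=V$ for a filling. We use \eqref{eq def V} and \eqref{eq def A} also when $N$ has a compact inner
boundary or $g$ is only piecewise smooth. The integral is then taken over the smooth part.

\begin{lemma}\label{lem change b}
The limit \eqref{eq def A} exists. By changing a test metric near infinity one can replace $b$ by any
other trace-free self-adjoint $b'$, with an arbitrarily small change of $\A$.
\end{lemma}

\begin{proof}
Replace $b$ in \eqref{eq end} by $\chi(r)b$, where $\chi$ is bounded in $C^2$. Then
$B_r=(\cosh r)(I+\epsilon b)$, where $\epsilon(r)$ and its first two derivatives are $O(e^{-2r})$, and
$\det(I+\epsilon b)=1+\epsilon^2\det b$. Let $K$, $H$ and $\mathring A$ be the Gauss curvature, mean curvature and
trace-free second fundamental form of the level surfaces. Then
\[
R=2K-2\partial_rH-\tfrac32H^2-|\mathring A|^2 .
\]
We have $K=-(1+O(e^{-2r}))\cosh^{-2}r$ and $|\mathring A|=O(e^{-2r})$. Also $H=\partial_r\log\det B_r$ and
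$\partial_rH$ differ by $O(e^{-4r})$ from their values for $b=0$. Hence $R=-6+O(e^{-4r})$, and the integrand of
\eqref{eq def A} is $(\cosh^2r+O(e^{-2r}))\,dr\,dv_{\hat g}$. So the limit exists. Turning $b$ off on $[r,r+1]$ and
turning $b'$ on in $[r+1,r+2]$ changes it by $O(e^{-2r})$.
\end{proof}

\subsection{Results from hyperbolic geometry}
The first lemma combines Thurston's hyperbolization theorem for Haken manifolds, the Dehn filling
theorem for geometrically finite manifolds \cite{BO88,Br04}, and the Ahlfors--Bers theory \cite{Ma16}.

\begin{lemma}\label{lem hyperbolize}
Let $N_0$ be a compact, connected, oriented, irreducible and atoroidal $3$-manifold whose boundary
consists of $X\neq\emptyset$ and possibly some tori. Then $X$ has a filling $M$ such that $M\cup X$ is a Dehn
filling of $N_0$ along these tori, and the cores of the added solid tori are homotopically nontrivial.
\end{lemma}

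The next lemma is a well-known consequence of the theorems of Brooks and Agol.

\begin{lemma}\label{lem closing}
Let $M$ be a connected filling and $r\geq r_0$. There are closed oriented hyperbolic $3$-manifolds $Z_i$
and embeddings $M_r\to Z_i$ such that the pulled back metrics converge smoothly to the metric of $M$.
\end{lemma}

\begin{proof}
By \cite{Bk86} there are arbitrarily small quasiconformal deformations $M'=\mathbb H^3/\Gamma'$ of $M$ whose
conformal boundary has a circle packing with triangular interstices. They contain copies of $M_r$ whose
metrics are arbitrarily close to the given one. Remove from $M'$ the half-spaces over the discs of the
packing and over the dual discs. What remains is a convex manifold of finite volume, with two families
of totally geodesic faces meeting at right angles. Doubling along one family and then along the other
gives a complete oriented hyperbolic manifold of finite volume, which is covered by $M'$.

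Finitely generated subgroups of its fundamental group are separable \cite[\S9]{Ag13}. By Scott's
criterion \cite{Sc78}, the copy of $M_r$ in $M'$ embeds isometrically in a finite cover. By Thurston's Dehn
filling theorem this cover is a geometric limit of closed hyperbolic manifolds. Now take a diagonal
sequence.
\end{proof}

\begin{lemma}\label{lem surface systole}
A closed oriented hyperbolic surface of genus at most $6$ has a simple closed geodesic of length less
than $5.8$.
\end{lemma}

\begin{proof}
A shortest closed geodesic is simple. If its length is $\ell$, then the surface contains an embedded open
disc of radius $\ell/2$. Comparing areas gives $\cosh(\ell/2)\leq2\mathsf g-1$, so $\ell<5.78$ when $\mathsf g\leq5$.
For $\mathsf g=6$, Fortier Bourque and Petri \cite{FBP} proved $\ell<5.79$.
\end{proof}

\subsection{Conformal correction and corners}
Let $\|Z\|$ denote the simplicial volume, scaled so that it equals the volume when $Z$ is a closed
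hyperbolic $3$-manifold. It is additive under connected sums and under gluing along incompressible tori,
and it does not increase under Dehn filling (\cite[\S6.5]{Th}, \cite{So81}). Perelman's work \cite{Pe03}
implies that, for a closed oriented $3$-manifold $Z$,
\begin{equation}\label{eq Perelman}
R_g\geq-6\quad\Longrightarrow\quad\vol(Z,g)\geq\|Z\|
\end{equation}
(see \cite{AST} and \cite[\S93]{KL08}). The integrand in \eqref{eq def A} is chosen because it controls the
volume after the scalar curvature has been restored to $-6$.

\begin{lemma}\label{lem conformal}
Every metric $g$ on a closed oriented $3$-manifold $Z$ satisfies $\int_Z(R^-/6)^{3/2}dv_g\geq\|Z\|$.
\end{lemma}

\begin{proof}
We may assume that $Z$ is connected and $\|Z\|>0$. By \eqref{eq Perelman} and scaling, $Z$ has no metric with
$R\geq0$. So there is $w>0$ such that $w^4g$ has scalar curvature $-6$, that is, $-8\Delta w+Rw=-6w^5$.
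Multiplying by $w$ and integrating gives
\[
6\int w^6\leq\int R^-w^2\leq\Big(\int(R^-)^{3/2}\Big)^{2/3}\Big(\int w^6\Big)^{1/3}.
\]
Hence $\int(R^-/6)^{3/2}\geq\int w^6=\vol(Z,w^4g)\geq\|Z\|$.
\end{proof}

Mean curvatures below are taken with respect to the outer normal, so that they are positive for
convex domains.

\begin{lemma}\label{lem Miao} $($\cite[Proposition 3.1]{Mi02}$)$
Let $g$ be obtained by gluing two Riemannian manifolds by an isometry of their compact boundaries,
whose mean curvatures satisfy $H_1+H_2\geq0$. Then $g$ is a uniform limit of smooth metrics $g_\delta$, which equal
$g$ outside the $\delta$-neighborhood of the gluing surface and whose scalar curvatures are bounded below
independently of $\delta$.
\end{lemma}

If such a metric $g$ is otherwise as in the definition of a test metric, we call it a \emph{test metric with a
corner}. Then $\A(g_\delta)\to\A(g)$, since the integrands are bounded and differ only on sets whose volume
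tends to zero.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Existence and length estimates for minimizers}\label{sect length}

We prove Theorem \ref{thm length} in three steps. We first compare test metrics with fillings, then
show that minimizers exist, and finally test a minimizer against its Dehn surgeries.

\subsection{Volume comparison}

\begin{theorem}\label{thm comparison}
Let $(N,g)$ be a test metric for $X$, possibly with a corner.

\noindent$($i$)$ We have $\A(g)\geq\Vm(X)$.

\noindent$($ii$)$ If $M$ is a filling and some diffeomorphism $N\cup X\to M\cup X$ is the identity on $X$, then
$\A(g)\geq V(M)$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem Miao} we may assume that $g$ is smooth. For (i), decompose $N\cup X$ into prime summands,
and cut those with nonempty boundary along the tori of their torus decompositions. Let $N_0$ be the
disjoint union of the pieces which meet $X$. These pieces have a boundary component of genus at least
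two, so they are not Seifert fibered and hence are atoroidal. Applying Lemma \ref{lem hyperbolize} to each of
them gives a filling $M$ of $X$. Let $L\subset M$ be the union of the cores of the added solid tori. For (ii), use the
given $M$, with $N_0=N\cup X$ and $L=\emptyset$. In both cases we show that $\A(g)\geq V(M)$.

By Lemma \ref{lem change b} we may assume that $g$ agrees with the metric of $M$ on $X\times[r,\infty)$, where
$r\geq r_0$ and $L\subset M_r$. Apply Lemma \ref{lem closing} to each component of $M$. We obtain closed, possibly
disconnected, hyperbolic manifolds $Z_i\supset M_{r+1}$. Let $Z_i'$ be the result of replacing $M_r\subset Z_i$ by $N_r$.

We claim that $\|Z_i'\|\geq\|Z_i\|$ for large $i$. Since $M_r$ has convex boundary in $Z_i$, its components are
$\pi_1$-injective. So the components of $L$ have infinite order in the fundamental group. Let $Y_i$ be the exterior
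of $L$ in $Z_i$. A compressing disc for $\partial Y_i$ would therefore be bounded by a meridian, and would give a
nonseparating sphere in $Z_i$. This is impossible, so $\partial Y_i$ is incompressible. Now $Y_i$ is the union of $N_0$
and $Z_i\setminus M_r$. Thus $Z_i'$ is built from $Y_i$ and the remaining pieces of $N$ by gluing along incompressible
tori and taking connected sums. Hence $\|Z_i'\|\geq\|Y_i\|\geq\|Z_i\|$.

Give $Z_i'$ the metric which equals $g$ on $N_r$, equals the metric of $Z_i$ outside $M_{r+1}$, and interpolates with a
fixed cutoff function on $X\times[r,r+1]$. On this collar it converges smoothly to the metric of $M$.
Lemma \ref{lem conformal} gives
\[
0\leq\int_{Z_i'}(R^-/6)^{3/2}dv-\vol Z_i\ \longrightarrow\ \int_{N_r}(R^-/6)^{3/2}dv_g-\vol M_r ,
\]
and the limit is $\A(g)-V(M)$.
\end{proof}

\subsection{Existence of minimizers}

\begin{lemma}\label{lem existence}
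$X$ has a minimizer. For each $\ell_0>0$, only finitely many minimizers have no closed geodesic shorter
than $\ell_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem uniform end}, $\Vm(X)>-\infty$. Let $M^i$ be fillings with $V(M^i)\to\Vm(X)$. By the same lemma,
the volumes of $M^i_{r_0+1}$ are bounded. Passing to a subsequence, we may assume that $b_i\to b$ and that the
components of $M^i$ group the components of $X$ in a fixed way.

We apply the J{\o}rgensen--Thurston argument (\cite[\S5.11]{Th}). The injectivity radius on $\{r\geq r_0+1\}$ has
a uniform positive lower bound. So, for a small fixed Margulis constant, the thin part of $M^i$ consists of
tubes inside $M^i_{r_0+1}$. In each component of $M^i_{r_0+1}$ the complement of these tubes is connected, and the
volume bound bounds its diameter. A subsequence therefore converges geometrically, component by
component, to a complete hyperbolic manifold $M^\infty$ containing the ends $(X\times[r_0,\infty),g_b)$. We have
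$\vol M^\infty_{r_0}\leq\liminf\vol M^i_{r_0}$, and the other ends of $M^\infty$ are finitely many rank two cusps.
For large $i$, the manifold $M^i\cup X$ is diffeomorphic to a Dehn filling of $M^\infty\cup X$, by a map which is the
identity on $X$. Defining $V(M^\infty)$ by \eqref{eq def V}, we get $V(M^\infty)\leq\Vm(X)$.

Fix such an $i$. In each cusp $dt^2+e^{-2t}g_{T^2}$, replace $e^{-t}$ on $[T,T+1]$ by $e^{-T}f(t-T)$. Here $f>0$ is a fixed
function which equals $e^{-s}$ near $s=0$ and is constant near $s=1$. This region has curvature bounded
independently of $T$ and volume $O(e^{-2T})$. Close it at $t=T+1$ by a solid torus with the meridian prescribed by
$M^i$, with nonnegative curvature and a product collar. Such a solid torus is the mapping torus of a
rotation of a nonnegatively curved disc with a cylindrical collar.

We obtain test metrics on $M^i$ with $\A\to V(M^\infty)$ as $T\to\infty$. By Theorem \ref{thm comparison}(ii),
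$V(M^i)\leq V(M^\infty)\leq\Vm(X)$. So $M^i$ is a minimizer.

Finally, suppose the $M^i$ are distinct minimizers with no closed geodesic shorter than $\ell_0$. Then $M^\infty$ has no
cusp, so infinitely many $M^i$ are diffeomorphic relative to $X$. By Marden's isomorphism theorem \cite{Ma16}
they are the same filling, a contradiction.
\end{proof}

\subsection{Closed geodesics in minimizers}
Let $\gamma$ be a primitive closed geodesic in a filling, with complex length $\ell+i\theta$. Its \emph{tube radius} $u\geq0$
is half the least distance between two distinct lifts of $\gamma$ to $\mathbb H^3$.

\begin{lemma}\label{lem surgery}
In a minimizer, $\ell\geq\sqrt{4\pi^2-\theta^2}\,\tanh u$.
\end{lemma}

\begin{proof}
Otherwise there is $0<a<u$ with $\ell<\sqrt{4\pi^2-\theta^2}\,\tanh a$. The closed tube of radius $a$ about $\gamma$ is
embedded, and its metric is
\[
dt^2+\cosh^2t\,ds^2+\sinh^2t\,d\phi^2,\qquad 0\leq t\leq a,
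\]
with $(s,\phi)$ taken modulo $(0,2\pi)$ and $(\ell,\theta)$. Its boundary is a flat torus $T$ with mean curvature $2\coth2a$, its
volume is $\frac12|T|\tanh a$, and its meridian has length $2\pi\sinh a$. The vector $(\ell,\theta)$ gives a simple closed
geodesic $\mu$ on $T$ of length
\[
|\mu|=\big(\ell^2\cosh^2a+\theta^2\sinh^2a\big)^{1/2}<2\pi\sinh a .
\]
Define $0<a'<a$ by $2\pi\sinh a'=|\mu|$. Then $T$ also bounds a hyperbolic tube of radius $a'$ with meridian $\mu$.
Indeed, the cyclic cover of $T$ corresponding to $\mu$ is isometric to the boundary of the $a'$-neighborhood of a
line in $\mathbb H^3$, and the deck group extends to a loxodromic group.

Replace the old tube by the new one. Along $T$ we have $H_1+H_2=2\coth2a'-2\coth2a>0$. So we get a test
metric $g$ with a corner, and
\[
\A(g)=\Vm(X)+\tfrac12|T|(\tanh a'-\tanh a)<\Vm(X).
\]
This contradicts Theorem \ref{thm comparison}(i).
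\end{proof}

Tube radius estimates of the following kind are standard (cf. \cite{GMT}).

\begin{lemma}\label{lem tube}
If all closed geodesics of the filling have length at least $\ell_0$, then
\[
u\geq\frac{\ell_0}2-\frac\ell4\qquad\text{and}\qquad\cosh u\geq\frac{\sinh(\ell_0/2)}{\cosh(\ell/4)} .
\]
\end{lemma}

\begin{proof}
Write $\gamma$ also for the corresponding deck transformation, normalized to be diagonal in $SL(2,\mathbb C)$.
Let $\eta=(\eta_{jk})$ be a deck transformation which takes the axis of $\gamma$ to another lift at distance $2u$.
Let $q$ be a point of the axis nearest to that lift. For some $k$, the nontrivial element $\eta\gamma^k$ moves $q$ by at most
$2u+\ell/2$. This gives the first inequality.

The two lifts have no common endpoint, so $\eta_{11}\eta_{22}\neq0$. Their complex distance $\delta$ has real part $2u$ and
satisfies $\cosh^2(\delta/2)=\eta_{11}\eta_{22}$. Hence $|\eta_{11}\eta_{22}|\leq\cosh^2u$. Replacing $\eta$ by $\eta\gamma^k$
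preserves $\eta_{11}\eta_{22}$ and multiplies $|\eta_{11}/\eta_{22}|$ by $e^{k\ell}$. So we may assume that
$e^{-\ell/2}\leq|\eta_{11}/\eta_{22}|\leq e^{\ell/2}$. Since $\eta$ has translation length at least $\ell_0$,
\[
2\sinh(\ell_0/2)\leq|\tr\eta|\leq|\eta_{11}|+|\eta_{22}|\leq2\cosh u\,\cosh(\ell/4).\qedhere
\]
\end{proof}

\noindent{\it Proof of Theorem \ref{thm length}}.
Let $\gamma$ be a shortest closed geodesic in a minimizer. Since $|\theta|\leq\pi$, Lemma \ref{lem surgery} gives
$\ell\geq\sqrt3\pi\tanh u$. Lemma \ref{lem tube} with $\ell_0=\ell$ gives $u\geq\ell/4$ and $\cosh u\geq2\sinh(\ell/4)$.
If $\ell\leq4$, the first bound and the concavity of $\tanh$ yield
\[
\ell\geq\sqrt3\pi(\tanh1)\,\ell/4>1.03\,\ell ,
\]
which is absurd. The second bound yields
\[
\frac{\ell^2}{3\pi^2}+\frac1{4\sinh^2(\ell/4)}\geq1 .
\]
The left side is convex in $\ell$. It is less than $0.73$ at $\ell=4$ and less than $0.95$ at $\ell=5$. Hence $\ell>5$.

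Now let $\gamma$ be any primitive closed geodesic with $\theta=0$. Lemma \ref{lem surgery} and Lemma \ref{lem tube} with
$\ell_0=5$ give
\[
\frac{\ell^2}{4\pi^2}+\frac{\cosh^2(\ell/4)}{\sinh^2(5/2)}\geq1 .
\]
The left side is increasing, and at $\ell=5.8$ it is less than $0.853+0.139<1$. This proves (ii). Part (i) follows
from (ii) and Lemma \ref{lem existence}. \hfill$\square$

\vskip .2cm
We record a consequence for short curves on $X$.

\begin{lemma}\label{lem short curves}
If $M$ is a minimizer, then every simple closed geodesic of $X$ of length $a\leq7/5$ is null-homotopic in $M\cup X$.
\end{lemma}

\begin{proof}
By the collar lemma \cite[\S4.1]{Bu92}, the geodesic is the core of an embedded annulus of modulus
\[
m=\frac2a\arctan\frac1{\sinh(a/2)}>1.3 .
\]
Suppose it represents a nontrivial deck transformation $\eta$, with translation length $\ell$ and fixed points $0,\infty$.
The annulus lifts to an embedded annulus in the torus $(\mathbb C\setminus\{0\})/\langle\eta\rangle$. In the metric $|dz|/|z|$ this
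torus has area $2\pi\ell$, and every curve in the annulus homotopic to its core has length at least $\ell$. The extremal
length of these curves is $1/m$, so $1/m\geq\ell^2/(2\pi\ell)$. Thus $\ell\leq2\pi/m<5$, contrary to Theorem \ref{thm length}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Handlebody dominance in low genus}\label{sect main}

In this section we prove Theorem \ref{thm main}. We cut a filling along minimal surfaces and double the
pieces. When the double has least volume, one step of CRF forces the cut to be totally geodesic. Its closed
geodesics then have $\theta=0$, so the stronger bound in Theorem \ref{thm length}(ii) applies.

\subsection{Half fillings}
Let $X$ be connected. A \emph{compression body} over $X$ is obtained from $X\times[0,1]$ by attaching $2$-handles
along $X\times\{0\}$ and capping the resulting spheres with balls. Its boundary consists of $X=X\times\{1\}$ and an
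inner boundary, whose components have genus at most that of $X$. It is a handlebody exactly when the inner
boundary is empty. Cutting it along disjoint discs with boundary in $X$ gives compression bodies and balls
(see \cite{Bo83}).

A \emph{half filling} of $X$ is a complete hyperbolic manifold $W$ with one end of the form \eqref{eq end}, such that
$W\cup X$ is a compression body over $X$ and its inner boundary $\partial W$ is minimal. We allow $\partial W=\emptyset$, in which
case $W$ is a Schottky filling. The double $DW$ along $\partial W$ has conformal infinity $X\sqcup X^*$. If $\partial W=\emptyset$,
it is the disjoint union of $W$ and its mirror image.

\begin{lemma}\label{lem cut}
Let $M$ be a filling of $X_1\sqcup\dots\sqcup X_k$, where the $X_j$ are connected. There are half fillings $W_j$ of $X_j$ with
$\sum_jV(W_j)\leq V(M)$. If all $\partial W_j$ are empty, then $M=\bigsqcup_jW_j$.
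\end{lemma}

\begin{proof}
We argue as in \cite{AST}. Compressing the boundary as long as possible gives disjoint compression bodies
$C_j$ over the $X_j$, whose inner boundaries are incompressible in $M$ \cite{Bo83}. Among the components of these
inner boundaries choose one from each class of parallel surfaces.

We may place these surfaces in $M_{r_0}$, which is irreducible and has strictly convex boundary. By
\cite{FHS,HS88} their least area representatives are pairwise disjoint, and each is embedded or doubly covers an
embedded one-sided surface. Let $S$ be the union of the images. The chosen system is isotopic to $S$, with each
one-sided component replaced by the boundary of a tubular neighborhood.

Cut $M$ along $S$. Compared with cutting along all the inner boundaries, this only removes compact $I$-bundles.
So the piece $W_j$ containing the end over $X_j$ is diffeomorphic to $C_j\setminus X_j$, and is a half filling. The $W_j$ have
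disjoint interiors in $M$ and contain all its ends. Both assertions follow.
\end{proof}

\subsection{One step of conformal Ricci flow}

\begin{lemma}\label{lem step}
Let $(W,g)$ have ends of the form \eqref{eq end}, compact or empty boundary, and $R=-6$. Let $\rho$ be the distance to
$\partial W$ and $A=\nabla^2\rho$. Let $h$ be a compactly supported trace-free symmetric $2$-tensor with $h(\nabla\rho,\cdot)=0$
near $\partial W$. Then the metrics $g(s)=g(e^{sh}\,\cdot,\cdot)$ have the same volume form and the same boundary mean
curvature as $g$, and
\begin{equation}\label{eq first variation}
\frac d{ds}\Big|_{s=0}\A(g(s))=\frac14\int_W\langle E,h\rangle-\frac14\int_{\partial W}\langle A,h\rangle .
\end{equation}
\end{lemma}

\begin{proof}
The volume form is unchanged because $\tr h=0$. Near $\partial W$ each $g(s)$ has the form $d\rho^2+\sigma_\rho(s)$, and the
area form of $\sigma_\rho(s)$ does not depend on $s$. So neither does the mean curvature.

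At $s=0$ we have $\partial_sR=\dv\dv h-\langle E,h\rangle$ and $\partial_s(R^-/6)^{3/2}=-\frac14\partial_sR$. Taking the divergence of
$h(\nabla\rho,\cdot)=0$ gives $(\dv h)(\nabla\rho)=-\langle A,h\rangle$. The outer normal is $-\nabla\rho$, so
$\int_W\dv\dv h=\int_{\partial W}\langle A,h\rangle$. This proves \eqref{eq first variation}.
\end{proof}

To compare with \eqref{eq crf}, note that the pressure which keeps $R=-6$ under the variation $h-2pg$ solves
$(-\Delta+3)p=\frac14\partial_sR$. The right side of \eqref{eq first variation} is formally the resulting change of volume
$-3\int p$, and for $h=-2E$ without boundary it is \eqref{eq crf volume}. In our argument the conformal correction is
carried out by Lemma \ref{lem conformal}. On the double of a half filling, $E$ is the measure $-2A\,\delta_{\partial W}$, so CRF
tells us to move in the direction of $A$.

\begin{lemma}\label{lem double}
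Every half filling $W$ of a connected $X$ satisfies $2V(W)\geq\Vm(X\sqcup X^*)$. If equality holds, then $\partial W$ is totally
geodesic and $DW$ is a minimizer.
\end{lemma}

\begin{proof}
This is clear if $\partial W=\emptyset$. Otherwise let $h=\zeta(\rho)\mathring A$. Here $\mathring A$ is the trace-free part of $A$ on the level
surfaces of $\rho$, and $\zeta$ is a cutoff function with small support and $\zeta(0)=1$. By Lemma \ref{lem step}, $\partial W$ is
minimal for each $g(s)$. So the double of $g(s)$ is a test metric with a corner, and Theorem \ref{thm comparison}(i) gives
\[
2\A(g(s))\geq\Vm(X\sqcup X^*)\quad\text{for all }s .
\]
At $s=0$ this is the stated inequality. If equality holds there, the derivative at $s=0$ vanishes. Since $E=0$ on
$W$ and $h=A$ on $\partial W$, \eqref{eq first variation} gives $\int_{\partial W}|A|^2=0$. Then $DW$ is a smooth hyperbolic manifold,
and it is a filling of $X\sqcup X^*$ with $V(DW)=2V(W)$.
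\end{proof}

\subsection{Minimizers are handlebodies}

\begin{lemma}\label{lem no mirror}
Let $X$ be connected and satisfy the hypothesis of Theorem \ref{thm main}. Let $W$ be a half filling of $X$ with
$2V(W)=\Vm(X\sqcup X^*)$. Then $\partial W=\emptyset$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem double}, $\partial W$ is totally geodesic and $DW$ is a minimizer. The simple closed geodesics of $X$ of
length at most $7/5$ are pairwise disjoint \cite[\S4.1]{Bu92}. By Lemma \ref{lem short curves} they are null-homotopic in
the compactification of $DW$, and hence in its retract $W\cup X$. By Dehn's lemma they bound disjoint discs in $W\cup X$.
Cutting along these discs gives balls and compression bodies over surfaces of genus at most $6$. So every
component $\Sigma$ of $\partial W$ has genus at most $6$.

Such a $\Sigma$ is a closed oriented hyperbolic surface. By Lemma \ref{lem surface systole} it has a simple closed geodesic of
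length less than $5.8$. As $\Sigma$ is totally geodesic and two-sided, this is a primitive closed geodesic of $DW$ with
$\theta=0$. This contradicts Theorem \ref{thm length}(ii), so $\partial W$ has no component.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm main}}.
Let $X_1,\dots,X_k$ be the components of $X$, and put $m_j=\frac12\Vm(X_j\sqcup X_j^*)$. By Lemmas \ref{lem double} and
\ref{lem no mirror}, every half filling $W$ of $X_j$ or of $X_j^*$ satisfies
\begin{equation}\label{eq half bound}
V(W)\geq m_j,\quad\text{with equality only if }\partial W=\emptyset .
\end{equation}
The half $X_j\times[0,\infty)$ of the Fuchsian filling has $V=0$ and nonempty boundary. Hence $m_j<0$.

By Theorem \ref{thm length}(i), $X_j\sqcup X_j^*$ has a minimizer. Lemma \ref{lem cut} turns it into half fillings of $X_j$ and $X_j^*$
whose renormalized volumes add up to at most $2m_j$. So equality holds in \eqref{eq half bound} for both, and $X_j$ has a
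Schottky filling with $V=m_j$. Taking the disjoint union over $j$ gives $\Vm(X)\leq\sum_jm_j$.

By Theorem \ref{thm length}(i), $X$ has a minimizer. Let $M$ be any one, and let the $W_j$ be given by Lemma \ref{lem cut}. Then
\[
\sum_jm_j\leq\sum_jV(W_j)\leq V(M)=\Vm(X)\leq\sum_jm_j .
\]
By \eqref{eq half bound}, $V(W_j)=m_j<0$ and $\partial W_j=\emptyset$ for every $j$. Hence $M$ is the disjoint union of the Schottky
fillings $W_j$. \hfill$\square$

\begin{remark}
(i) Theorem \ref{thm main} also identifies the metrics of least renormalized volume among all test metrics with
$R\geq-6$. For these, $V(g)\geq\A(g)\geq\Vm(X)$. Equality forces $R=-6$, and then Lemma \ref{lem step} with $h=-2\zeta E$, for
cutoff functions $\zeta\geq0$, forces $E=0$. So $g$ is a minimizer.

(ii) The genus enters only through Lemma \ref{lem surface systole}. The number $6$ may be replaced by any $\mathsf g$ such that all
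closed oriented hyperbolic surfaces of genus at most $\mathsf g$ have systole at most $5.8$. Lemma \ref{lem surgery} gives no
information on geodesics of length at least $2\pi$, so the method does not reach surfaces of large systole.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{MaRW}

\bibitem[Ag13]{Ag13} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and
J. Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem[AST]{AST} I. Agol, P. Storm and W. Thurston, \emph{Lower bounds on volumes of hyperbolic Haken
3-manifolds}, with an appendix by N. Dunfield, J. Amer. Math. Soc. \textbf{20} (2007), 1053--1077.

\bibitem[Bo83]{Bo83} F. Bonahon, \emph{Cobordism of automorphisms of surfaces}, Ann. Sci. \'Ecole Norm. Sup.
\textbf{16} (1983), 237--270.

\bibitem[BO88]{BO88} F. Bonahon and J.-P. Otal, \emph{Vari\'et\'es hyperboliques \`a g\'eod\'esiques arbitrairement
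courtes}, Bull. London Math. Soc. \textbf{20} (1988), 255--261.

\bibitem[Br04]{Br04} K. Bromberg, \emph{Hyperbolic cone-manifolds, short geodesics, and Schwarzian
derivatives}, J. Amer. Math. Soc. \textbf{17} (2004), 783--826.

\bibitem[Bk86]{Bk86} R. Brooks, \emph{Circle packings and co-compact extensions of Kleinian groups}, Invent.
Math. \textbf{86} (1986), 461--469.

\bibitem[Bu92]{Bu92} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem[CMW]{CMW} E. Colafranceschi, D. Marolf and Z. Wang, \emph{A trace inequality for Euclidean
gravitational path integrals (and a new positive action conjecture)}, arXiv:2309.02497.

\bibitem[CGS]{CGS} T. Cremaschi, V. Giovannini and J.-M. Schlenker, \emph{Filling Riemann surfaces by
hyperbolic Schottky manifolds of negative volume}, arXiv:2405.07598.

\bibitem[DKM]{DKM} M. Dahl, K. Kr\"oncke and S. McCormick, \emph{A volume-renormalized mass for
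asymptotically hyperbolic manifolds}, arXiv:2307.06196.

\bibitem[Fi04]{Fi04} A. Fischer, \emph{An introduction to conformal Ricci flow}, Classical Quantum Gravity
\textbf{21} (2004), S171--S218.

\bibitem[FBP]{FBP} M. Fortier Bourque and B. Petri, \emph{Linear programming bounds for hyperbolic
surfaces}, arXiv:2302.02540.

\bibitem[FHS]{FHS} M. Freedman, J. Hass and P. Scott, \emph{Least area incompressible surfaces in
3-manifolds}, Invent. Math. \textbf{71} (1983), 609--642.

\bibitem[GMT]{GMT} D. Gabai, R. Meyerhoff and N. Thurston, \emph{Homotopy hyperbolic 3-manifolds are
hyperbolic}, Ann. of Math. \textbf{157} (2003), 335--431.

\bibitem[HS88]{HS88} J. Hass and P. Scott, \emph{The existence of least area surfaces in 3-manifolds}, Trans.
Amer. Math. Soc. \textbf{310} (1988), 87--114.

\bibitem[KL08]{KL08} B. Kleiner and J. Lott, \emph{Notes on Perelman's papers}, Geom. Topol. \textbf{12}
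(2008), 2587--2855.

\bibitem[KS08]{KS08} K. Krasnov and J.-M. Schlenker, \emph{On the renormalized volume of hyperbolic
3-manifolds}, Comm. Math. Phys. \textbf{279} (2008), 637--668.

\bibitem[LQZ]{LQZ} P. Lu, J. Qing and Y. Zheng, \emph{Conformal Ricci flow on asymptotically hyperbolic
manifolds}, arXiv preprint, January 2018.

\bibitem[MM04]{MM04} J. Maldacena and L. Maoz, \emph{Wormholes in AdS}, JHEP \textbf{02} (2004), 053.

\bibitem[Ma16]{Ma16} A. Marden, \emph{Hyperbolic manifolds: an introduction in 2 and 3 dimensions},
Cambridge Univ. Press, 2016.

\bibitem[MaRW]{MaRW} D. Marolf, M. Rota and J. Wien, \emph{Handlebody phases and the polyhedrality of the
holographic entropy cone}, arXiv:1705.10736.

\bibitem[MRW]{MRW} H. Maxfield, S. Ross and B. Way, \emph{Holographic partition functions and phases for
higher genus Riemann surfaces}, arXiv:1601.00980.

\bibitem[Mi02]{Mi02} P. Miao, \emph{Positive mass theorem on manifolds admitting corners along a
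hypersurface}, Adv. Theor. Math. Phys. \textbf{6} (2002), 1163--1182.

\bibitem[Pe03]{Pe03} G. Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.

\bibitem[Sc78]{Sc78} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc.
\textbf{17} (1978), 555--565.

\bibitem[So81]{So81} T. Soma, \emph{The Gromov invariant of links}, Invent. Math. \textbf{64} (1981), 445--454.

\bibitem[SV26]{SV26} \emph{Scalar curvature, volume comparison and renormalised volume}, arXiv:2612.12750.

\bibitem[Th]{Th} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem[VP19]{VP19} F. Vargas Pallete, \emph{Upper bounds on renormalized volume for Schottky groups},
arXiv:1905.03303.

\bibitem[Yi08a]{Yi08a} X. Yin, \emph{Partition functions of three-dimensional pure gravity}, Commun. Number
Theory Phys. \textbf{2} (2008), 285--324.

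\bibitem[Yi08b]{Yi08b} X. Yin, \emph{On non-handlebody instantons in 3D gravity}, JHEP \textbf{09} (2008), 120.

\end{thebibliography}

\end{document}
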